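\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheoremstyle{break}{9pt}{9pt}{\itshape}{}{\bfseries}{.}{\newline}{}
\theoremstyle{break}
\newtheorem{bthm}{Theorem}
\newtheorem{bcor}{Corollary}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation and conventions}
\newtheorem{rem}[thm]{Remark}

\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\B{\mathbf{B}}
\def\O{{\mathcal O}}
\def\D{{\Delta}}
\def\eps{\varepsilon}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fd{\mathfrak{d}}
\def\ord{\operatorname{ord}}
\def\Supp{\operatorname{Supp}}
\def\Spec{\operatorname{Spec}}

\begin{document}

\title[Restricted base loci on a rational fourfold]{A big line bundle on a rational fourfold with non-closed restricted base locus}
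\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it 2020 Mathematics Subject Classification}: Primary 14C20. Secondary 14J35, 14F18.}

\begin{abstract}
We construct a big line bundle on a smooth complex rational fourfold whose restricted base locus has infinitely many irreducible components of codimension two, and so is not Zariski closed. The example is explicit and defined over $\QQ$. On the same fourfold we find a segment in the big cone along which an asymptotic order of vanishing is positive and tends to zero exponentially fast.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Consider a big $\QQ$-divisor $D$ on a smooth complex projective variety $Y$, and write $\B(D)$ for its stable base locus. The part of $\B(D)$ that is forced by the numerical class of $D$ is the restricted base locus \cite[Def.~1.12]{elmnp}
\[ \B_-(D) = \bigcup_{A} \B(D+A), \]
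where the union is over the ample $\QQ$-divisors $A$. It is also called the diminished base locus or the non-nef locus, and it is empty exactly when $D$ is nef.

A priori $\B_-(D)$ is only a countable union of subvarieties. We call the maximal subvarieties contained in it its irreducible components. Finitely many of them are divisors, and these support the negative part in the divisorial Zariski decomposition of Nakayama \cite{nak} and Boucksom \cite{b}. On a surface there are no other components. Whether $\B_-(D)$ is closed in general was left open by Ein, Lazarsfeld, Musta\c{t}\u{a}, Nakamaye and Popa, both for big $\QQ$-divisors and for $\RR$-divisors \cite[Introduction and Rmk.~1.13]{elmnp}; see also \cite[\S 2]{mus}.

For $\RR$-divisors the answer is negative. Lesieutre \cite[Thm.~1.1]{les} found a pseudoeffective class on a threefold, and a big class on a fourfold, whose restricted base loci are infinite unions of curves. Both classes are irrational, as they come from an eigenvector for a sequence of Cremona transformations. More recently a nef and big class with non-closed polar locus was constructed in \cite{pol}. That is a different locus, since $\B_-$ is empty for a nef class.

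We answer the question for line bundles on complex fourfolds.

\begin{bthm}
\label{main}
There exist a smooth rational projective fourfold $Y$, a big Cartier divisor $D$ on $Y$, a prime divisor $E \subset Y$ and pairwise disjoint irreducible surfaces $F_1, F_2, \ldots \subset E$, all defined over $\QQ$, such that
\[ F_j \subseteq \B_-(D) \ \mbox{ for every } j \geq 1, \qquad E \not\subseteq \B_-(D). \]
In particular $\B_-(D)$ is not Zariski closed. All but finitely many $F_j$ are irreducible components of $\B_-(D)$.
\end{bthm}

So the finiteness that holds in codimension one fails already in codimension two. We do not know whether a line bundle on a complex threefold can have non-closed restricted base locus. This is the only dimension left, because taking products gives

\begin{bcor}
\label{alldim}
For every $n \geq 4$ there is a big Cartier divisor $D$ on a smooth rational projective $n$-fold such that $\B_-(D)$ has infinitely many irreducible components of codimension two. Neither the sets $\B(mD+A)$, for a fixed ample $A$, nor the zero sets of the asymptotic multiplier ideals $\mathcal{J}(\|mD\|)$ become constant for large $m$.
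\end{bcor}

Our second result concerns the numerical invariants that detect $\B_-(D)$.

\begin{defn}
Let $E \subset Y$ be a prime divisor. The {\bf asymptotic order of vanishing} of a big $\QQ$-divisor $D$ along $E$ is
\[ \ord_E\|D\| = \inf \{ \ord_E \D : \D \geq 0, \ \D \sim_{\QQ} D \}. \]
\end{defn}

This function extends continuously to the cone of big real classes \cite[Thm.~A]{elmnp}, and by \cite[Prop.~2.8]{elmnp}
\begin{equation}
\label{crit}
E \subseteq \B_-(D) \ \mbox{ if and only if } \ \ord_E\|D\| > 0.
\end{equation}
It is piecewise linear on varieties with finitely generated linear series, but it need not be locally polynomial in general \cite[Introduction]{elmnp}. We show that it need not even satisfy a {\L}ojasiewicz inequality.

\begin{bthm}
\label{main2}
In Theorem {\rm \ref{main}} one can choose $Y, D, E$, together with a second prime divisor $E' \subset Y$, so that $\ord_E\|D - tE'\| > 0$ for all small $t > 0$ and
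\[ \lim_{t \to 0^+} t \, \log \ord_E\|D - tE'\| \]
exists, is finite and is negative.
\end{bthm}

The example starts from a quadrilateral of lines in $\PP^3$, with a weighted blow-up at two points of each side. As one travels around the quadrilateral, the leading exponents of a section are governed by a linear recurrence of order three. We choose the weights so that its characteristic roots are $16$, $-\frac12$ and $\frac18$. Two roots are small, which allows an extremal solution to decay. All the roots are rational, which keeps $D$ rational.

The fourfold is birational to a $\PP^1$-bundle over this threefold whose monodromy around the quadrilateral has infinite order. We impose a multiplicity at one point. This condition is met again after each turn, at a new point of the fibre and with a smaller but still positive effect. The $j$-th turn produces the surface $F_j$.

Several ingredients have well-known precedents. Non-torsion line bundles of degree zero have been a source of base loci since Zariski \cite{z}, and split projective bundles since Cutkosky \cite{c}. The periodic chain of cones in Section \ref{val} is modelled on the cusp constructions of Hirzebruch \cite{h} and Tsuchihashi \cite{t}. The patching of ideals in Section \ref{proof} is an algebraic form of the gluing of plurisubharmonic functions used by P\u{a}un \cite{p}, and by Collins and Tosatti \cite{ct} in their proof of Nakamaye's theorem \cite{n}.

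\section{A cycle of ruled surfaces}
\label{cycle}

\begin{notn}
Varieties are complex. Pull-backs of divisors, and inverse images of ideals, are often denoted by the same letter. We fix the numbers
\[ a = \tfrac{97}{16}, \qquad b = \tfrac{125}{8}, \qquad c = a+b-2 = \tfrac{315}{16}, \]
which are chosen so that
\begin{equation}
\label{roots}
t^3 - bt^2 - at + 1 = (t-16)(t+\tfrac12)(t-\tfrac18).
\end{equation}
We also fix the integers
\[ d = 2 \cdot 113 \cdot 133 = 30058, \qquad r = \frac{d}{a+1} = 4256, \qquad r' = \frac{d}{b+1} = 1808. \]
Note that $4r' < 4r < d$.
\end{notn}

Let $z_0, \ldots, z_3$ be coordinates on $\PP^3$, with indices read modulo $4$. Set
\[ \Gamma_i = \{z_i = z_{i+1} = 0\}, \qquad q_i = \Gamma_{i-1} \cap \Gamma_i, \qquad C = \Gamma_0 \cup \Gamma_1 \cup \Gamma_2 \cup \Gamma_3. \]
Thus $\Gamma_i$ joins $q_i$ to $q_{i+1}$. At $q_i$ we always put $z_{i+2} = 1$ and use the coordinates $z_{i-1}, z_i, z_{i+1}$. There the ideal of $C$ is $\mathcal{I}_C = (z_i, z_{i-1}z_{i+1})$. Let
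\[ \ell = z_0+z_1+z_2+z_3, \qquad \ell' = z_0+2z_1+4z_2+8z_3, \qquad g = (\ell \ell')^{d/2}. \]
On $\Gamma_i$ the forms $\ell$ and $\ell'$ vanish at two distinct points $o_i$ and $o_i'$, which are not nodes of $C$.

\begin{defn}
Consider the ideal sheaves
\[ \fb_0 = \prod_{i=0}^3 (z_i^r, z_{i+1}^{r'}), \qquad \fc = \fb_0 + (g), \]
and let $W \to \PP^3$ be the normalized blow-up of $\fc$. Write $\fc \O_W = \O_W(-G)$ and $G = \sum_i (G_i + G_i')$, where the Cartier divisors $G_i$ and $G_i'$ lie over $o_i$ and $o_i'$. Let $h$ be the pull-back of the hyperplane class and set
\[ H = dh - G, \qquad \fb = \fb_0 \cdot \O_W(G) \subseteq \O_W, \qquad M = \O_W(G_0 - G_0'). \]
\end{defn}

\begin{lemma}
\label{W}
\begin{itemize}
\item[(i)] The zero set of $\fb$ is the strict transform of $C$, and it maps isomorphically onto $C$. Along it, $g$ is a local equation of $G$.
\item[(ii)] The functions $z_i/\ell$, $z_{i+1}/\ell$, $f_0 := z_0z_2/\ell^2$ and $f_1 := z_1z_3/\ell^2$ are regular near the strict transform of $\Gamma_i$, and vanish on it.
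\end{itemize}
\end{lemma}

\begin{proof}
We only need to look over a small affine neighbourhood $\Spec R$ of $o_i$ or $o_i'$, on which we put $z_{i+2} = 1$. Since $\fc = \fb_0 + (g)$, the zero set of $\fb$ lies in the chart where $g$ generates $\fc\O_W$. This chart is the normalization of $\Spec R[z_i^r/g, z_{i+1}^{r'}/g]$, and on it $\fb$ is generated by the two fractions. So the zero set of $\fb$ is finite over $\Gamma_i$, and by Krull's theorem it has no isolated points. It is therefore the strict transform of $\Gamma_i$. This is finite and birational over the smooth curve $\Gamma_i$, which proves (i).

At the point of the strict transform over $o_i$, the functions $z_i^r/\ell^{d/2}$ and $z_{i+1}^{r'}/\ell^{d/2}$ are regular. As $2r' < 2r < d/2$ and $W$ is normal, $z_i/\ell^2$ and $z_{i+1}/\ell^2$ are regular there too. This gives (ii).
\end{proof}

From now on we regard $C$, $\Gamma_i$, $q_i$, $o_i$ and $o_i'$ as lying in $W$. The next lemma describes the monodromy of $M$ around $C$. Put $\lambda = 2^{d/2}$.

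\begin{lemma}
\label{flat}
For $n \in \ZZ$ there are open neighbourhoods $U_n$ of $\Gamma_n$ in $W$, depending only on $n$ modulo $4$, and generators $\theta_n$ of $M$ on $U_n$, such that
\[ \theta_{n+4} = \lambda \theta_n \qquad \mbox{and} \qquad \theta_n/\theta_{n-1} \equiv 1 \bmod \mathcal{I}_C \ \mbox{ near } q_n. \]
\end{lemma}

\begin{proof}
View $M$ as a sheaf of rational functions. Set $\theta_0' = (\ell'/\ell)^{d/2}$, $\theta_1' = \theta_2' = \theta_3' = 8^{d/2}$ and $\theta_{n+4}' = \lambda\theta_n'$. By Lemma \ref{W}(i), $\theta_n'$ generates $M$ near $\Gamma_n$. The function $\ell'/\ell$ has value $4$ at $q_0$ and $8$ at $q_1$, so $\theta_n'(q_n) = \theta_{n-1}'(q_n)$ for all $n$.

The function $z_n/\ell$ vanishes on $\Gamma_{n-1}$ and $\Gamma_n$. On $\Gamma_{n+1}$ it has degree one and vanishes at $q_{n+1}$. Likewise $z_{n+1}/\ell$ vanishes on $\Gamma_n$ and $\Gamma_{n+1}$, while on $\Gamma_{n-1}$ it has degree one and vanishes at $q_n$. Hence there are rational functions $\rho_+, \rho_-$ of one variable, with $\rho_{\pm}(0) = 1$, such that
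\[ \theta_n := \rho_+(z_n/\ell) \, \rho_-(z_{n+1}/\ell) \, \theta_n' \]
agrees with $\theta_l'$ on $\Gamma_l$ for $l = n-1, n, n+1$. The functions $\rho_\pm$ depend only on $n$ modulo $4$. By Lemma \ref{W}(ii), $\theta_n$ generates $M$ near $\Gamma_n$. Finally $\theta_n$ and $\theta_{n-1}$ agree on both branches of $C$ at $q_n$.
\end{proof}

Let $p : X = \PP(\O_W \oplus M) \to W$ and let $\xi$ be the tautological class, so that $p_*\O_X(\xi) = \O_W \oplus M$. Then $X$ is a normal rational projective fourfold, containing the cycle of ruled surfaces $Z_i = p^{-1}(\Gamma_i)$.

Over $U_n$, the ratio of the sections $(0,\theta_n)$ and $(1,0)$ of $\xi$ is a fibre coordinate $y_n$. Dividing by the $k$-th power of $(1,0)$, we write sections of $k\xi$ as polynomials of degree at most $k$ in $y_n$. Lemma \ref{flat} gives
\begin{equation}
\label{y}
y_{n+4} = \lambda y_n, \qquad y_n/y_{n-1} \equiv 1 \bmod (z_n, z_{n-1}z_{n+1}) \ \mbox{ near } p^{-1}(q_n).
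\end{equation}

\begin{lemma}
\label{L}
There is an integer $N \geq 1$ such that the $\QQ$-Cartier divisor
\[ L = 2NH - ch + \xi \]
has the following property. If $f : X' \to X$ is a resolution with $\fb\O_{X'} = \O_{X'}(-R_{\fb})$, then $f^*L - NR_{\fb}$ is nef and big.
\end{lemma}

\begin{proof}
Let $W' \to W$ be the normalized blow-up of $\fb$, and write $\fb\O_{W'} = \O_{W'}(-R')$. Then $W'$ is the normalized blow-up of $\PP^3$ along $\fc\fb_0$, and $\fc\fb_0\O_{W'} = \O_{W'}(-2G-R')$. Since $d + 4r \leq 2d-1$, the sheaf $\fc\fb_0(2d-1)$ is globally generated. Hence $2H - R'$ is ample on $W'$.

The divisor $\xi - ch$ is ample on the fibres of $X \times_W W' \to W'$, so $N(2H-R') + \xi - ch$ is ample for $N \gg 0$. Its pull-back under the birational morphism $X' \to X \times_W W'$ is $f^*L - NR_{\fb}$.
\end{proof}

We fix such an $N$. We can now define the example.

\begin{defn}
\label{Y}
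Let $\Phi = p^{-1}(q_0)$, with coordinate $y = y_0$, and let $P \in \Phi$ be the point $y = 1$. Note that $X$ is smooth along $\Phi$. Let $X_1 \to X$ be the weighted blow-up of $\Phi$ with weights $(1,1,3)$ on $(z_{-1}, z_0, z_1)$. Let $Y \to X_1$ be a projective resolution that makes the ideal of $P$ invertible and is an isomorphism over the smooth points of $X_1$ not lying over $P$. Write $\pi : Y \to X$ for the composite.

Let $E \subset Y$ be the strict transform of the exceptional divisor of $X_1$, and let $E' \subset Y$ be the prime divisor with $\ord_{E'} = \ord_P$. For $\delta \geq 0$ set
\[ D_\delta = \pi^*L - (3+\delta)E' - \tfrac72 E. \]
The equations
\begin{equation}
\label{chart}
z_{-1} = t\zeta_1, \qquad z_0 = t, \qquad z_1 = t^3\zeta_2
\end{equation}
define coordinates $(t,\zeta_1,\zeta_2,y)$ on an open subset of $Y$, which meets $E$ in $\{t = 0, \ y \neq 1\}$. For $j \geq 1$ let $F_j \subset E$ be the closure of $\{t = 0, \ y = \lambda^j\}$.
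\end{defn}

All of this can be done over $\QQ$. The surfaces $F_j$ are pairwise disjoint, since they lie over distinct points of $\Phi$.

\section{Monomial valuations along the cycle}
\label{val}

In this section we bound the vanishing of sections of multiples of $L$ from below. Throughout, $k$ is a positive multiple of $16$. We begin with a single side of the quadrilateral.

A section $\sigma$ of $k(2NH-ch)$ on $U_i$ can be viewed as a rational form of degree $k(2Nd-c)$ on $\PP^3$, regular along $\Gamma_i \setminus \{o_i,o_i'\}$. So it has an expansion
\begin{equation}
\label{exp}
\sigma = \sum_{x_i, x_{i+1} \geq 0} \phi_{x_i x_{i+1}}(z_{i-1}, z_{i+2}) \, z_i^{x_i} z_{i+1}^{x_{i+1}},
\end{equation}
whose coefficients are rational forms on $\Gamma_i$ with poles at most at $o_i$ and $o_i'$.

\begin{lemma}
\label{side}
Let $(x_i,x_{i+1})$ be minimal, for the componentwise order, among the exponents occurring in \eqref{exp}. Let $x_{i-1}$ and $x_{i+2}$ be the orders of $\phi = \phi_{x_i x_{i+1}}$ at $q_i$ and $q_{i+1}$. Then
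\[ x_{i-1} + x_{i+2} \leq a x_i + b x_{i+1} - kc. \]
\end{lemma}

\begin{proof}
Put $z_{i+2} = 1$, so that $z_i, z_{i+1}, \ell$ are affine coordinates on $\PP^3$ centred at $o_i$. Consider the dominant morphism $\mathbb{A}^3 \to \PP^3$ given by
\[ z_i = \zeta_1 t^{16(a+1)}, \qquad z_{i+1} = \zeta_2 t^{16(b+1)}, \qquad \ell = t^{32}. \]
Near the origin $\fc$ pulls back to the principal ideal $(t^{16d})$, so the morphism lifts to $W$ there. The ideal $\fb$ pulls back to $(\zeta_1^r,\zeta_2^{r'})$, so the origin is sent to $o_i \in U_i$. Hence the pull-back of the form $\sigma$ is regular at the origin and divisible by $t^{32Nkd}$.

By the minimality of $(x_i,x_{i+1})$, the coefficient of $\zeta_1^{x_i}\zeta_2^{x_{i+1}}$ in this pull-back is $t^{16(a+1)x_i + 16(b+1)x_{i+1}}\phi$, where $\phi$ is regarded as a function of $\ell = t^{32}$. Therefore
\[ 2\ord_{o_i}\phi \geq 2Nkd - (a+1)x_i - (b+1)x_{i+1}. \]
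The same holds at $o_i'$. As $\phi$ has no other poles,
\[ x_{i-1} + x_{i+2} + \ord_{o_i}\phi + \ord_{o_i'}\phi \leq \deg\phi = 2Nkd - kc - x_i - x_{i+1}, \]
and the lemma follows.
\end{proof}

To combine these inequalities over many sides we unroll the cycle.

\begin{defn}
Let $\mathcal{R}$ be the three-dimensional space of real sequences $m = (m_n)_{n\in\ZZ}$ with
\begin{equation}
\label{rec}
m_{n-1} + m_{n+2} = a m_n + b m_{n+1} \quad \mbox{for all } n.
\end{equation}
By \eqref{roots} it has the basis $16^n$, $(-2)^{-n}$, $8^{-n}$. Let $e_n \in \mathcal{R}^*$ be the functional $m \mapsto m_n$. Any three consecutive $e_n$ form a basis of $\mathcal{R}^*$. We denote by $\tau_n$ the cone spanned by $e_{n-1}, e_n, e_{n+1}$, and we set $S_n = e_{n-1}+e_n+e_{n+1}$.
\end{defn}

\begin{lemma}
\label{seg}
Let $n \geq 1$ and $u(t) = (1-t)(e_{-1}+e_0+3e_1) + tS_n$. There are numbers $0 = t_0 < t_1 < \dots < t_{n+1} = 1$ such that
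\begin{itemize}
\item[(i)] $u(t_{i+1})$ is a combination of $e_i$ and $e_{i+1}$ with positive coefficients, for $0 \leq i < n$;
\item[(ii)] $u(t) \in \tau_i$ for $t \in [t_i,t_{i+1}]$ and $0 \leq i \leq n$.
\end{itemize}
\end{lemma}

\begin{proof}
The sequence $\eta_l = 16^l + 8^{-l} - 2(-2)^{-l}$ lies in $\mathcal{R}$. It vanishes for $l = 0$ and is positive for $l \neq 0$. For $t \in [0,1]$, the functional $u(t)$ is a non-negative combination of the $e_l$ with at least three positive coefficients, so it is positive on every translate of $\eta$. Suppose that $u(t) = \alpha e_i + \beta e_{i+1}$. Evaluating on the translates of $\eta$ that vanish at $i+1$ and at $i$, we get $\alpha, \beta > 0$.

Let $\chi^{(i)} \in \mathcal{R}$ be the sequence whose terms of index $i-1, i, i+1, i+2$ are $-1, 0, 0, 1$. Its annihilator is the span of $e_i$ and $e_{i+1}$. Since $a, b \geq 1$, induction in both directions using \eqref{rec} shows that $\chi^{(i)}$ is non-decreasing. In particular $u(1)(\chi^{(i)}) > 0$ for $i < n$.

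Now suppose that $t_i$ has been found and $i < n$. Then $u(t_i) \in \tau_i$ has a positive coefficient on $e_{i-1}$, so $u(t_i)(\chi^{(i)}) < 0$. Let $t_{i+1} \in (t_i,1)$ be the zero of $u(t)(\chi^{(i)})$. The first paragraph gives (i). Both $u(t_i)$ and $u(t_{i+1})$ lie in $\tau_i$ for $0 \leq i \leq n$, which gives (ii).
\end{proof}

Let $s$ be a non-zero section of $kL$ on $X$. Along $\Phi$ it has an expansion
\[ s = \sum_{x = (x_{-1},x_0,x_1)} \psi_x(y) \, z_{-1}^{x_{-1}} z_0^{x_0} z_1^{x_1}, \qquad \psi_x \in \CC[y], \quad \deg\psi_x \leq k. \]
We call $x$ a {\bf leading exponent} of $s$ if $\psi_x \neq 0$ and $x_{-1}+x_0+3x_1$ is as small as possible, that is, equal to $\ord_E(\pi^*s)$.

\begin{prop}
\label{conc}
Let $x$ be a leading exponent of $s$, and let $m \in \mathcal{R}$ be defined by $m_l = x_l/k - 1$ for $l = -1,0,1$. Fix $\zeta \in \CC^*$, and for each $i$ let $Q_i \in p^{-1}(q_i)$ be the point $y_i = \zeta$. Then for every $n \geq 1$
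\[ \ord_{Q_n} s \leq k(3 + S_n(m)) + \ord_{y=\zeta}\psi_x. \]
\end{prop}

\begin{proof}
We use the notation of Lemma \ref{seg}. For $t \in [t_i,t_{i+1}]$ write $u(t) = \sum_l u_l(t)e_l$, with $u_l(t) = 0$ unless $|l-i| \leq 1$. The functions $u_l$ are non-negative, continuous and piecewise affine on $[0,1]$.

Let $t_* = t_{i+1}$ with $0 \leq i < n$, and let $\eps > 0$ be small. The identity $u(t_*-\eps) + u(t_*+\eps) = 2u(t_*)$ is a linear relation among $e_{i-1},\dots,e_{i+2}$, so it is a multiple of \eqref{rec}. Hence, with $\kappa = u_{i-1}(t_*-\eps) \geq 0$ and for arbitrary real numbers $\mu_l$,
\begin{equation}
\label{kink}
\sum_l \big(u_l(t_*-\eps) + u_l(t_*+\eps) - 2u_l(t_*)\big)\mu_l = \kappa\,(\mu_{i-1} + \mu_{i+2} - a\mu_i - b\mu_{i+1}).
\end{equation}

First take $\mu$ to be the indicator function of the even, or of the odd, integers. The right side of \eqref{kink} is then $\kappa(1-a)$ or $\kappa(1-b)$, which is not positive. So $\sum_{l \, \mathrm{even}} u_l$ and $\sum_{l \, \mathrm{odd}} u_l$ are concave on $[0,1]$. They are non-negative at $0$ and at least $1$ at $1$. It follows that
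\begin{equation}
\label{weights}
u_i(t) \geq t \quad \mbox{and} \quad u_{i-1}(t) + u_{i+1}(t) \geq t \qquad \mbox{for } t \in [t_i,t_{i+1}], \ 0 \leq i \leq n.
\end{equation}

For $t \in [t_i,t_{i+1}]$, expand $s$ at $Q_i$ as a power series in $z_{i-1}, z_i, z_{i+1}, y_i-\zeta$. Give these variables the weights $u_{i-1}(t), u_i(t), u_{i+1}(t), t$, and let $v_t(s)$ be the least weight of a monomial that occurs. By \eqref{y} and \eqref{weights}, substituting $y_{i-1}$ for $y_i$, or conversely, cannot lower the least weight. So $v_t(s)$ may also be computed with $y_{i-1}-\zeta$ as the fourth variable. We claim that
\[ \varphi(t) = v_t(s) - k\sum_l u_l(t) \]
is well defined and concave on $[0,1]$.

Only the finitely many componentwise minimal exponents matter, so on each interval $[t_i,t_{i+1}]$ the function $\varphi$ is a minimum of finitely many affine functions. It remains to examine $t_* = t_{i+1}$ for $0 \leq i < n$. On both sides of $t_*$ we use the variable $y_i$. Write
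\[ s = \sum_\gamma \sigma_\gamma \, (y_i-\zeta)^\gamma, \qquad \sigma_\gamma \in H^0(U_i, k(2NH-ch)), \]
and expand each $\sigma_\gamma$ as in \eqref{exp}. Both definitions of $v_{t_*}(s)$ give the minimum of
\[ u_i(t_*)x_i' + u_{i+1}(t_*)x_{i+1}' + t_*\gamma \]
over the triples $(x_i',x_{i+1}',\gamma)$ that occur. Thus $\varphi$ is well defined and continuous.

Choose a triple attaining this minimum. By Lemma \ref{seg}(i), the pair $(x_i',x_{i+1}')$ is a componentwise minimal exponent of $\sigma_\gamma$. Let $x_{i-1}'$ and $x_{i+2}'$ be the orders of its coefficient at $q_i$ and $q_{i+1}$, and put $\mu_l = x_l' - k$ for $i-1 \leq l \leq i+2$. Since $c = a+b-2$, Lemma \ref{side} says that
\[ \mu_{i-1} + \mu_{i+2} \leq a\mu_i + b\mu_{i+1}. \]
The exponent $(x_{i-1}',x_i',x_{i+1}',\gamma)$ occurs in $s$ at $Q_i$, and $(x_i',x_{i+1}',x_{i+2}',\gamma)$ occurs at $Q_{i+1}$. Therefore
\[ \varphi(t) \leq \sum_l u_l(t)\mu_l + t\gamma \]
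for $t$ near $t_*$, with equality at $t_*$. Now \eqref{kink} gives $\varphi(t_*-\eps) + \varphi(t_*+\eps) \leq 2\varphi(t_*)$, and the claim is proved.

Finally, the exponent $(x, \ord_{y=\zeta}\psi_x)$ occurs in $s$ at $Q_0$. Hence
\[ \varphi(t) \leq k\,u(t)(m) + t\ord_{y=\zeta}\psi_x \qquad \mbox{for } t \in [0,t_1], \]
with equality at $t = 0$ because $x$ is a leading exponent. The right side is affine on $[0,1]$ and $\varphi$ is concave, so the inequality also holds at $t = 1$. Since $\varphi(1) = \ord_{Q_n}s - 3k$, this is the assertion.
\end{proof}

The solution of \eqref{rec} that will turn out to be extremal is the following.

\begin{defn}
Let $m^* \in \mathcal{R}$ be the sequence $m_n^* = \frac{21}{10}(-2)^{-n} + \frac25 \, 8^{-n}$. For $j \in \ZZ$ put
\[ w_j = -S_{4j}(m^*) = \tfrac{63}{20}\,16^{-j} - \tfrac{73}{20}\,4096^{-j}, \qquad \mbox{and let} \quad w = \sum_{j\geq1} w_j. \]
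\end{defn}

\begin{rem}
\label{mstar}
These formulas give:
\begin{itemize}
\item[(i)] $(m_{-1}^*,m_0^*,m_1^*) = (-1,\frac52,-1)$, and $m_n^* \geq -1$ for all $n$. Indeed $m_n^* > 0$ if $n$ is even or $n \leq -3$, while $m_n^* \geq -\frac{21}{80}$ if $n \geq 3$.
\item[(ii)] $w_j > 0$ for $j \geq 1$, and $w_j \leq -\frac12$ for $j \leq 0$.
\item[(iii)] $\sum_{j>J} w_j < \frac14\,16^{-J}$ for $J \geq 0$. In particular $w < \frac14$.
\end{itemize}
\end{rem}

For an effective $\QQ$-divisor $\D$ on $Y$ and $j \geq 1$ we define
\[ \nu_j(\D) = \ord_{F_j}\big((\D - (\ord_E\D)E)|_E\big). \]
This number is additive and homogeneous in $\D$, and it is zero if $F_j \not\subseteq \Supp\D$.

\begin{prop}
\label{lower}
There is a constant $C_0 > 0$ such that the following hold for every rational $\delta \geq 0$.
\begin{itemize}
\item[(i)] Every effective $\QQ$-divisor $\D' \sim_\QQ D_\delta + \frac72E$ has $\ord_E\D' \geq \frac72$.
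\item[(ii)] Every effective $\QQ$-divisor $\D \sim_\QQ D_\delta$ satisfies $\sum_{j\geq1}\nu_j(\D) \leq 1$ and
\[ \nu_j(\D) \geq \delta + w_j - C_0\,16^{4j}\ord_E\D \qquad \mbox{for all } j \geq 1. \]
\end{itemize}
\end{prop}

\begin{proof}
Let $\D'$ be as in (i). As $X$ is normal, there are $k$ and a section $s$ of $kL$ on $X$ such that $\pi^*s$ has divisor $k(\D' + (3+\delta)E')$. In particular $\ord_P s \geq (3+\delta)k$. Let $x$ be any leading exponent of $s$ and let $m$ be as in Proposition \ref{conc}.

Choosing $\zeta$ with $\psi_x(\zeta) \neq 0$, we get $S_n(m) \geq -3$ for all $n \geq 1$. So the coefficient of $16^n$ in $m$ is non-negative. The functional $\Lambda = 16e_1 + 6e_0 - e_{-1}$ kills $(-2)^{-n}$ and $8^{-n}$ and is positive on $16^n$. Hence $\Lambda(m) \geq 0$. Now
\begin{equation}
\label{three}
\ord_E\D' - \tfrac72 = m_{-1} + m_0 + 3m_1 + \tfrac32 = \tfrac16\Lambda(m) + \tfrac76(m_{-1}+1) + \tfrac13(m_1+1).
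\end{equation}
The three summands on the right are non-negative, and (i) follows.

For (ii) take $\D' = \D + \frac72E$. The three summands in \eqref{three} are affine coordinates on $\mathcal{R}$ centred at $m^*$, and each of them lies between $0$ and $\ord_E\D$. So the coefficients of $m - m^*$ in the basis $16^n, (-2)^{-n}, 8^{-n}$ are bounded by a fixed multiple of $\ord_E\D$. This gives an absolute constant $C_0$ with
\[ |S_n(m) - S_n(m^*)| \leq C_0\,16^n\ord_E\D \qquad \mbox{for all } n \geq 0. \]
Apply Proposition \ref{conc} with $\zeta = \lambda^j$ and $n = 4j$. Since $y_{4j} = \lambda^jy_0$, we have $Q_{4j} = P$. Thus
\[ \tfrac1k\ord_{y=\lambda^j}\psi_x \geq \delta - S_{4j}(m) \geq \delta + w_j - C_0\,16^{4j}\ord_E\D. \]
In the chart \eqref{chart}, the divisor $k(\D - (\ord_E\D)E)|_E$ has equation $\sum_x \psi_x(y)\zeta_1^{x_{-1}}\zeta_2^{x_1}$, where $x$ runs over the leading exponents. Distinct leading exponents give distinct monomials in $\zeta_1,\zeta_2$, so $k\nu_j(\D) = \min_x\ord_{y=\lambda^j}\psi_x$. This proves the lower bound on $\nu_j(\D)$. The bound on the sum holds because each $\psi_x$ has degree at most $k$.
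\end{proof}

\section{Proof of Theorem \ref{main}}
\label{proof}

We now show that Proposition \ref{lower}(i) is sharp for $\delta = 0$. To do so we perturb $m^*$ until it tends to $+\infty$ in both directions, and we wind the resulting chain of monomials finitely many times around the cycle.

\begin{prop}
\label{upper}
Let $\delta \in [0,\frac12]$ and $\eps > 0$ be rational numbers. For $j \geq 1$ put
\[ \beta_j = \max\{0, \ \delta + w_j - \eps\,16^{4j}\}, \]
and assume that $\sum_j\beta_j \leq 1$. Then $D_\delta$ is big and $\ord_E\|D_\delta\| \leq 50\eps$.
\end{prop}

\begin{proof}
The $\beta_j$ are rational and only finitely many are non-zero. For $n \in \ZZ$ set $x_n = 1 + m_n^* + \eps\,16^n$. These numbers are rational, they are positive by Remark \ref{mstar}(i), and they tend to $+\infty$ as $n \to \pm\infty$. They satisfy
\begin{equation}
\label{affrec}
x_{n-1} + x_{n+2} = ax_n + bx_{n+1} - c.
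\end{equation}
Fix $n_0 \geq 1$ with $x_{\pm n_0} \geq N(r+r')$. Take $k$ so divisible that all the $k\beta_j$ are integers, as are $kx_n/r$ and $kx_n/r'$ for $|n| \leq n_0+1$.

\smallskip
\noindent {\it Step 1: ideals near the ruled surfaces.}
For $-n_0 \leq n < n_0$ consider the rational form
\[ \sigma_n = g^{2Nk} \, z_{n-1}^{kx_{n-1}} \, z_{n+2}^{kx_{n+2}} \, \big(z_n^r/g\big)^{kx_n/r} \, \big(z_{n+1}^{r'}/g\big)^{kx_{n+1}/r'}. \]
By \eqref{affrec} it has degree $k(2Nd-c)$. By Lemma \ref{W}(i) it is a regular section of $k(2NH-ch)$ near $\Gamma_n$. Shrink the four open sets $U_i$ so that $\sigma_n$, $f_0$ and $f_1$ are regular on $U_n$. On $p^{-1}(U_n)$ define the ideal
\[ \fd_n = (\sigma_n) \cdot \prod_{j\geq1} (y_n - \lambda^j, f_0, f_1)^{k\beta_j}. \]
Here $\sigma_n$ and $y_n-\lambda^j$ stand for local equations of the corresponding sections of $k(2NH-ch)$ and of $\xi$. The bundle $\O_X(\xi)$ is generated by its sections on $p^{-1}(U_n)$, and $\sum_j k\beta_j \leq k$. Hence
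\begin{equation}
\label{gen}
\fd_n \otimes \O_X(kL) \ \mbox{ is generated by its sections on } p^{-1}(U_n).
\end{equation}
For $i \in \ZZ/4$ define, on $p^{-1}(U_i)$,
\[ \fa_i = \fb^{Nk} + \sum_{\substack{-n_0 \leq n < n_0 \\ n \equiv i \bmod 4}} \fd_n. \]

\smallskip
\noindent {\it Step 2: patching.}
Let $|n| < n_0$. At $q_n$, both $\sigma_{n-1}$ and $\sigma_n$ are units times $z_{n-1}^{kx_{n-1}}z_n^{kx_n}z_{n+1}^{kx_{n+1}}$, and $(f_0,f_1) = \mathcal{I}_C$. By Lemma \ref{flat} it follows that $\fd_{n-1} = \fd_n$ at every point of $p^{-1}(q_n)$.

At each node $q_n$ we have $z_n^{r+r'} \in \fb$. By the choice of $n_0$, the two ends of the chain are therefore absorbed: $\fd_{-n_0} \subseteq \fb^{Nk}$ along $p^{-1}(q_{-n_0})$, and $\fd_{n_0-1} \subseteq \fb^{Nk}$ along $p^{-1}(q_{n_0})$. We conclude that $\fa_{i-1} = \fa_i$ at every point of $Z_{i-1} \cap Z_i$.

Remove from $p^{-1}(U_i)$ the surface $Z_{i+2}$ and the points of $Z_{i\pm1}$ at which $\fa_i \neq \fa_{i\pm1}$. What remains is an open neighbourhood of $Z_i$. On these four neighbourhoods the ideals $\fa_i$ agree on overlaps, since all of them are trivial off $Z = \bigcup_i Z_i$. So there is a coherent ideal $\fa \supseteq \fb^{Nk}$ on $X$ that is trivial off $Z$ and equals $\fa_i$ near $Z_i$.

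\smallskip
\noindent {\it Step 3: nefness.}
Let $\mu : Y' \to Y$ be a birational morphism from a smooth projective variety such that $\fa\O_{Y'} = \O_{Y'}(-R_\fa)$ and $\fb\O_{Y'} = \O_{Y'}(-R_\fb)$. Put $f = \pi\mu$ and
\[ B = kf^*L - R_\fa = k(f^*L - NR_\fb) + (NkR_\fb - R_\fa). \]
The first summand is nef and big by Lemma \ref{L}, and the second is effective. So $B$ is big, and $B \cdot T \geq 0$ for every irreducible curve $T \not\subseteq \Supp(NkR_\fb - R_\fa)$.

Let $T$ be an irreducible curve in that support. Then $f(T) \subseteq Z_i$ for some $i$. In the local ring at the generic point of $T$, the principal ideal $\fa\O_{Y'}$ is not generated by $\fb^{Nk}$, so it is generated by one of the $\fd_n$ with $n \equiv i$. By \eqref{gen} it is generated by a single section of $\fd_n\otimes\O_X(kL)$ on $p^{-1}(U_i)$. This gives a section of $B$ that is regular near $T$ and does not vanish identically on $T$. Hence $B \cdot T \geq 0$, and $B$ is nef.

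\smallskip
\noindent {\it Step 4: the orders of $\fa$ along $E'$ and $E$.}
Near $\Phi$ the ideal $\fa$ is the sum of $\fb^{Nk}$ and of the ideals $\fd_{4j}$. At $P$ the first has order $2r'Nk \geq (3+\delta)k$. The section $\sigma_{4j}$ has order
\[ k(x_{4j-1}+x_{4j}+x_{4j+1}) \geq k(3 - w_j + \eps\,16^{4j}). \]
For $j \leq 0$ this is at least $(3+\delta)k$ by Remark \ref{mstar}(ii). For $j \geq 1$ we have $y_{4j}(P) = \lambda^j$, so the $j$-th factor in the definition of $\fd_{4j}$ adds $k\beta_j$ to the order. The total is again at least $(3+\delta)k$. Thus $\ord_{E'}\fa \geq (3+\delta)k$.

None of the functions $y_0-\lambda^j$ vanishes identically on $\Phi$, so
\[ \ord_E\fa \leq \ord_E\fd_0 = k(x_{-1}+x_0+3x_1) = k\big(\tfrac72 + (\tfrac1{16}+1+48)\eps\big) \leq k(\tfrac72 + 50\eps). \]
Now
\[ k(D_\delta + \tfrac72E) = \mu_*B + \big(\mu_*R_\fa - (3+\delta)kE'\big), \]
and the divisor in parentheses is effective, with coefficient $\ord_E\fa$ along $E$. As $B$ is nef and big, Kodaira's lemma provides effective $\QQ$-divisors $\QQ$-linearly equivalent to $B$ with arbitrarily small coefficient along the strict transform of $E$. So $D_\delta+\frac72E$ is big, and its asymptotic order along $E$ is at most $\frac72+50\eps$. By Proposition \ref{lower}(i), subtracting $\frac72E$ does not change the sections of divisible multiples. Both assertions follow.
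\end{proof}

\begin{proof}[Proof of Theorem {\rm \ref{main}}]
Take $Y$, $E$ and $F_j$ as in Definition \ref{Y}, and let $D = 16D_0$. This is a Cartier divisor, and $\B_-(D) = \B_-(D_0)$.

For $\delta = 0$ we have $\sum_j\beta_j \leq w < 1$, so Proposition \ref{upper} applies to every rational $\eps > 0$. Hence $D_0$ is big and $\ord_E\|D_0\| = 0$. By \eqref{crit} we get $E \not\subseteq \B_-(D_0)$.

Write $D_0 \sim_\QQ A + \Theta$ with $A$ ample and $\Theta$ effective. Suppose that $F_j \not\subseteq \B_-(D_0)$ for some $j \geq 1$. Then for every rational $\eps > 0$ there is an effective $\Theta_\eps \sim_\QQ D_0 + \eps A$ whose support does not contain $F_j$. In particular $\ord_E\Theta_\eps = \nu_j(\Theta_\eps) = 0$. The divisor
\[ \D_\eps = \frac{1}{1+\eps}(\Theta_\eps + \eps\Theta) \]
is effective and $\QQ$-linearly equivalent to $D_0$. Both $\ord_E\D_\eps$ and $\nu_j(\D_\eps)$ tend to $0$ with $\eps$. Proposition \ref{lower}(ii) then gives $w_j \leq 0$, contradicting Remark \ref{mstar}(ii). So $F_j \subseteq \B_-(D_0)$ for all $j \geq 1$. The union of the $F_j$ is Zariski dense in $E$, and therefore $\B_-(D_0)$ is not closed.

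If $F_j$ is not an irreducible component of $\B_-(D_0)$, then it lies in a prime divisor contained in $\B_-(D_0)$. Such a divisor is a component of $\Theta$ and is different from $E$. There are finitely many of these, and each contains only finitely many $F_j$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm \ref{alldim}}]
For a big Cartier divisor $D$ and an ample divisor $A$ on a smooth projective variety, $\B_-(D)$ is the increasing union of the sets $\B(mD+A)$ by \cite[Prop.~1.19]{elmnp}. It is also the increasing union of the zero sets of $\mathcal{J}(\|mD\|)$, by \cite[Rmk.~2.6 and Prop.~2.8]{elmnp}. So the second assertion follows from the first.

With $Y$ and $D$ as in Theorem \ref{main}, consider the big line bundle $\O_Y(D) \boxtimes \O(1)$ on $Y \times \PP^{n-4}$. By the first description of $\B_-$ and the K\"unneth formula, its restricted base locus is $\B_-(D) \times \PP^{n-4}$. All but finitely many of the $F_j \times \PP^{n-4}$ are irreducible components of this set.
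\end{proof}

\section{Exponentially small orders of vanishing}
\label{small}

Raising the multiplicity at $P$ by $\delta$ adds $\delta$ to the lower bound for every $\nu_j$, while the sum of the $\nu_j$ stays at most $1$. So only about $1/\delta$ turns around the cycle can contribute. Each turn changes the scale of $\ord_E$ by the factor $16^4$, and this gives the exponential rate.

\begin{proof}[Proof of Theorem {\rm \ref{main2}}]
Let $\delta \in (0,\frac12]$ be rational and put $J = \lfloor(1-w)/\delta\rfloor$.

Apply Proposition \ref{upper} with $\eps = 16^{-4J}$. We have $\beta_j \leq \delta + w_j$ for $j \leq J$. For $j > J$ we have $\beta_j = 0$, because $\delta + w_j < 1$. Hence $\sum_j\beta_j \leq J\delta + w \leq 1$. It follows that $D_\delta$ is big and $\ord_E\|D_\delta\| \leq 50 \cdot 16^{-4J}$.

Conversely, let $\D \sim_\QQ D_\delta$ be effective. Adding the inequalities of Proposition \ref{lower}(ii) for $1 \leq j \leq J+3$, we obtain
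\[ 2C_0\,16^{4(J+3)}\ord_E\D \geq (J+3)\delta + w - 1 - \sum_{j>J+3}w_j. \]
Here $(J+3)\delta \geq 1 - w + 2\delta$. By Remark \ref{mstar}(iii) the last sum is less than $16^{-(J+3)} \leq \frac{1}{16(J+3)} \leq \delta$. So the right side is at least $\delta$.

We have thus found constants $C_1, C_2 > 0$ such that
\[ C_1\,\delta\,16^{-4(1-w)/\delta} \leq \ord_E\|D_\delta\| \leq C_2\,16^{-4(1-w)/\delta} \]
for all rational $\delta \in (0,\frac12]$. By continuity the same bounds hold for real $\delta$ in this interval. Since $D - tE' = 16D_{t/16}$, the order $\ord_E\|D-tE'\|$ is positive for $0 < t \leq 8$, and
\[ \lim_{t\to0^+} t\,\log\ord_E\|D - tE'\| = -64(1-w)\log 16 < 0. \qedhere \]
\end{proof}

\end{document}
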